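\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem*{theorem-non}{Theorem}
\newtheorem{lmm}[subsubsection]{Lemma}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{context}[subsubsection]{Context}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem*{rmk-non}{Remark}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
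\newcommand{\RG}{R\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fr}{Fr}

\title{Vanishing cycles and local root numbers of regular arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a regular model of a curve over a $p$-adic field, with $p$ odd. We compute the local $\eps$-factor of the vanishing cycles of $X$, and hence the local root number of the Jacobian, as a Gauss sum attached to the singular scheme of $X$. The special fiber may be non-reduced and the ramification may be wild. This refines Bloch's conductor formula for curves. The proof uses two results on regular schemes of any dimension: the cohomology of Milnor tubes computes the ramification filtration on nearby cycles, and there is a Thom--Sebastiani formula for adding a square in mixed characteristic.
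\end{abstract}

\tableofcontents

\section{Introduction}

On a regular scheme over a trait, vanishing cycles are closely tied to coherent invariants of the singular locus. A.~Blanc, M.~Robalo, B.~To\"en and G.~Vezzosi (\cite{brtv}) recover their inertia invariant part from the dg category of singularities of the special fiber. M.~Pippi (\cite{pi}) extends this to zero loci of sections of vector bundles. The goal behind these works was Bloch's conductor formula, which involves all of the ramification. That formula is due to S.~Bloch for curves (\cite{bl}), to K.~Kato and T.~Saito for normal crossings fibers (\cite{ks}), and to D.~Beraldo and M.~Pippi in general (\cite{bp1}, \cite{bp2}).

We first recall the case of curves. Let $K$ be a finite extension of $\Q_p$, with residue field $k$ of cardinality $q$, and let $S=\Spec\Oc_K$. Let $X$ be a regular projective flat $S$-scheme whose generic fiber is a geometrically connected curve. The Jacobian ideal of $X/S$ is the product of the ideal of a divisor $D$ and the ideal of a finite scheme $Z_0$. Let $\nu$ be the length of the $\Oc_K$-module $M=\Gamma(Z_0,\Oc_{Z_0})$. Put
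\[
V=-[\RG(X_{\bar k},R\Phi\overline{\Q}_\ell)],\qquad \mu=\dim V+\operatorname{Sw}V .
\]
Bloch's theorem, with the localized Chern class expanded by the residual intersection formula, says that
\begin{equation}\tag{B}\label{bloch}
\mu=\nu+D\cdot(K_{X/S}-D).
\end{equation}
In particular $\mu\equiv\nu$ modulo $2$, by adjunction.

The conductor is one of the two constants in the conjectural functional equation of the zeta function of an arithmetic surface. The other is the sign, a product of local root numbers, which according to Birch and Swinnerton-Dyer gives the parity of the Mordell--Weil rank of the Jacobian. It is natural to ask whether the singular scheme determines this constant too.

In equal characteristic, D.~Takeuchi (\cite{ta}) expresses the $\eps$-factor of an isolated singularity through the residue form on its Milnor algebra. This was the model for our formula. Over $p$-adic fields, root numbers are known for elliptic curves (see \cite{ro}, \cite{ko}), for tame reduction (\cite{bi1}) and for some wildly ramified hyperelliptic curves (\cite{bi2}). We know of no earlier formula in terms of a regular model that applies to an arbitrary curve. For the role of these signs in the parity conjecture, see \cite{dgkm}.

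The module $M$ carries a residue form $\qf{\,,}:M\times M\to K/\Oc_K$, with a discriminant $\disc M\in k^\times/k^{\times2}$ (Definition \ref{residue module}). Fix a uniformizer $\varpi$ and an additive character $\psi$ that is trivial on $\Oc_K$ but not on $\varpi^{-1}\Oc_K$. Let $\chi$ be the Legendre symbol of $k$ and let $\tau=-\sum_{a\in k}\psi(a^2/\varpi)$.

\begin{theorem-non}[\ref{main}]
Assume that $p$ is odd. Then
\[
\eps_0(V,\psi)=\tau^{\mu}\,q^{(\mu-\nu)/2}\sum_{\alpha\in M}\psi(\qf{\alpha,\alpha}).
\]
If $X_k$ has $m$ irreducible components, the root number of the Jacobian of $X_K$ is
\[
w=(-1)^{m-1+\nu}\,\chi\bigl((-1)^{(\mu+\nu)/2}\disc M\bigr).
\]
\end{theorem-non}

Every curve has a regular model, so together with \eqref{bloch} this gives the root number of every Jacobian at every odd prime. No extension of $K$ has to be computed.

Two ingredients of the proof hold in any dimension. Near a closed point, write a regular $S$-scheme as a hypersurface $g=0$. Let $T_r$ be the tube $\{v(g)\ge r\}$ in the open unit polydisc, and let $\Psi$ be the stalk of nearby cycles.

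\begin{theorem-non}[\ref{tubes}]
For rational $r>1$, the geometric cohomology of $T_r$ is the part of $\Psi$ fixed by the ramification group $G_K^{r-1}$. With Artin--Schreier coefficients, it is the isotypic part of $\Psi$ for the corresponding character of $G_K^{r-1}$.
\end{theorem-non}

The case $r\to1$ concerns wild inertia invariants, and larger radii see every higher layer of the filtration. Such tubes were introduced by A.~Abbes and T.~Saito (\cite{as}), who use their connected components to define ramification groups. S.~Hattori (\cite{ha}) compared those components under tilting. Covers of $p$-power degree are also used by R.~Ooe and D.~Takeuchi (\cite{ot}) to study singular supports in mixed characteristic.

From the tubes we deduce that the vanishing cycles of $y^2=g$ are obtained from those of $g=0$ by an explicit operation $\Sigma$ (Theorem \ref{suspension}). In equal characteristic this is a case of the Thom--Sebastiani theorem of Deligne, Fu and Illusie (see \cite{il}). The operation multiplies $\eps$-factors by a known Gauss sum. It also turns symplectic representations into orthogonal ones, whose root numbers are characteristic classes by a theorem of Deligne.

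The remaining difficulty is global. When $D\neq0$, the local suspensions $y^2=g$ need not glue to a projective surface. We construct seven projective surfaces, each of which is a twisted suspension of $X$ away from finitely many points. In an alternating product, the twists and the contributions of those points cancel. For each surface we prove the required case of Saito's conjecture on Stiefel--Whitney classes, by the method that he used for hypersurfaces (\cite{sa}).

\begin{rmk-non}
We do not prove a root number formula in higher relative dimension, or for $p=2$. The last section explains where these hypotheses are used.
\end{rmk-non}

\section{Preliminaries and notation}

\subsection{Notation and conventions}
\begin{itemize}
\item $C$ is a completed algebraic closure of $K$, and $v(\varpi)=1$. We put $\psi_k(a)=\psi(a/\varpi)$ for $a\in k$, and $\psi_L=\psi\circ\Tr_{L/K}$. The prime $p$ is odd everywhere except in \S3, where it is arbitrary. We have $\tau^2=\chi(-1)q$.
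\item We fix an odd prime $\ell\ne p$ and work with coefficients $\Lambda=\overline{\mathbb F}_\ell$. Algebraic numbers that are integral at $\ell$ are mapped to $\Lambda$ through a fixed place.
\item $\Fr$ is a geometric Frobenius, and it corresponds to a uniformizer in class field theory. The unramified character with value $\lambda$ on $\Fr$ is $\lambda^{\deg}$.
\item $\Gamma_r=G_K^{r-1}$ in the upper numbering, so $\Gamma_{1+}$ is the wild inertia group. $I'$ is the kernel of the map from the inertia group onto $\Z_\ell(1)$.
\item A function on an adic space is \emph{small} if it is topologically nilpotent. We write $\phi\approx\phi'$ if $\phi=\phi'(1+\text{small})$.
\item For a power-bounded function $\phi$, $\Ac(\phi)$ is the Artin--Schreier sheaf with trace function $\psi_k(\phi)$. It depends only on $\phi$ modulo small functions. For any function $\phi$, or any section of the square of a line bundle, $\Kc(\phi)$ is the rank one sheaf of $\sqrt\phi$, extended by zero along $\phi=0$.
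\end{itemize}

\subsection{Reminders on local constants}

For a representation $U$ of $G_K$ over $\Lambda$, put $a(U)=\dim U+\operatorname{Sw}U$. Let $\eps_0(U)$ be the constant of \cite[\S\S5--6]{de1} for $\psi$ and the measure giving $\Oc_K$ volume $1$. It is multiplicative, inductive in degree zero and compatible with reduction modulo $\ell$. For an unramified character $\eta$ one has $\eps_0(U\otimes\eta)=\eta(\Fr)^{a(U)}\eps_0(U)$. For a tame character $\theta$,
\begin{equation}\label{tame eps}
\eps_0(\theta)=-\theta(\varpi)\,\mathfrak g(\theta^{-1}),\qquad \mathfrak g(\alpha)=-\sum_{a\in k^\times}\alpha(a)\psi_k(a).
\end{equation}
We also use
\[
\eps'(U)=\eps_0(U)/\det(-\Fr\mid U^{I'}),\qquad a'(U)=a(U)-\dim U^{I'} .
\]
These are trivial on unramified representations. They satisfy the same rule for unramified twists.

Let $r>1$ be rational and let $c\in\overline K$ with $v(c)=-r$. Suppose that $L/K$ is finite, with ramification index $e$ and different exponent $d$, and that $\Gamma_r\subset G_L$. Then $\Gamma_r=G_L^{er-d-1}$. A pair $(L,\theta)$, with $\theta$ a character of $G_L$, \emph{represents} $c$ if $c\approx c_L$ for some $c_L\in L$ and
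\[
\theta(1+z)=\psi_L(c_Lz)\qquad\text{for } z\in\mathfrak m_L^{er-d-1}.
\]
We use the following classical facts (cf. \cite[\S4]{dh}).
\begin{itemize}
\item Every $c$ is represented by a pair with $L/K$ Galois.
\item The restriction $\zeta_c=\theta|_{\Gamma_r}$ depends only on $c$ up to $\approx$. This gives a bijection from the classes of $c$ onto the non-trivial characters of $\Gamma_r/\Gamma_{r+}$.
\item Every character of an open subgroup $G_L\supset\Gamma_r$ that extends $\zeta_c$ represents $c$.
\end{itemize}
They follow from local class field theory, from the congruence $N(1+z)\equiv1+\Tr z$ beyond the last break, and from the divisibility of the value group of $\overline K^{\Gamma_r}$. We write $U_c$ for the $\zeta_c$-isotypic part of $U$. The integral defining $\eps_0(\theta,\psi_L)$ is concentrated on $c_L(1+\mathfrak m_L)$, so
\begin{equation}\label{wild eps}
\eps_0(\theta\eta,\psi_L)=\eta(c_L)^{-1}\eps_0(\theta,\psi_L)\qquad\text{for tame }\eta .
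\end{equation}

\subsection{Orthogonal representations and quadratic forms}

The Brauer lift of an orthogonal representation $U$ of a finite group over $\Lambda$ is virtually orthogonal (\cite[Appendix]{qu}). This defines Stiefel--Whitney classes of $U$. They can be computed from any virtually orthogonal lift, by restriction to a $2$-Sylow subgroup. Put $sw=1+sw_1+sw_2$. For representations of $G_K$, Deligne's theorem \cite{de2} gives
\begin{equation}\label{deligne}
\eps'(U)=W(U)\,q^{a'(U)/2},
\end{equation}
where $W(U)$ is a fourth root of unity that depends only on $sw(U)$.

For a quadratic form $Q=\qf{b_1,\dots,b_n}$, let $hw(Q)=\prod(1+(b_i))$, truncated in degree $2$. Over $K$, let $\gamma(Q)$ be the Weil index of $\psi\circ(-Q)$. It is a character of the Witt group, trivial on unimodular forms, and it is compatible with traces. By \eqref{tame eps}, $W(\Kc(b))=\gamma(\qf b)/\gamma(\qf1)$. This identity persists for every additive character, since both sides change by $(a,b)$ when $\psi$ is rescaled by $a$. We obtain
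\begin{gather}
W(U)=\gamma(Q)\quad\text{if } sw(U)=hw(Q)(1+\eta)\text{ with }\eta\in H^1(k,\Z/2),\label{sw hw}\\
W\bigl(\Ind_{L/K}(\Kc(b)-1)\bigr)=\gamma\bigl(\Tr_{L/K}(\qf b-\qf1)\bigr).\label{ind}
\end{gather}

Residue symbols on $\Oc_K[[z_1,\dots,z_n]]$ with $n+1$ denominators take values in $K/\Oc_K$. They are normalized by $\Res[dz/(z_1,\dots,z_n,\varpi)]=1/\varpi$. Let $R=\Oc_K[[z]]/(\phi_1,\dots,\phi_n)$ be finite over $\Oc_K$ with $R_K$ \'etale. Then $R$ is a self-dual lattice for $\Tr(\alpha\beta/\Jac\phi)$, by \cite{ss}. Hence, for a non-zero-divisor $u\in R$,
\begin{equation}\label{lattice}
\gamma\bigl(\Tr_{R_K/K}\qf{-u\Jac\phi}\bigr)=|R/u|^{-1/2}\sum_{\alpha\in R/u}\psi\Bigl(\Res\Bigl[\frac{\alpha^2\,dz}{\phi_1,\dots,\phi_n,u}\Bigr]\Bigr).
\end{equation}
In particular the left side is $1$ when $u$ is a unit.

\subsection{The residue form of an arithmetic surface}

Let $X$ be as in the introduction. Let $Z\subset X$ be the singular scheme of $X/S$, defined by the Jacobian ideal $J$. For a closed point $x\in Z$, let $K_x/K$ be the unramified extension with residue field $k(x)$. Since $X$ is regular, we can write
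\[
\widehat\Oc_{X,x}=\Oc_{K_x}[[x_1,x_2]]/(g),\qquad g(0)=\varpi .
\]
Let $g_1,g_2$ be the partial derivatives of $g$. Write $(g_1,g_2)\equiv d\cdot(g_1',g_2')$ modulo $g$, where $d$ is a local equation of $D$.

\begin{defn}\label{residue module}
The \emph{residue form} on $M_x=\Oc_{K_x}[[x_1,x_2]]/(g_1',g_2',g)$ is
\[
\qf{\alpha,\beta}=\Tr_{K_x/K}\Res\Bigl[\frac{\alpha\beta\,dx_1dx_2}{g_1',\,g_2',\,g}\Bigr].
\]
We give $M=\bigoplus_{x\in Z_0}M_x$ the orthogonal sum of these forms. Write $M$ as an orthogonal sum of modules $(\Oc_K/\varpi^{n_i})e_i$ with $\qf{e_i,e_i}=u_i/\varpi^{n_i}$, and put
\[
\disc M=\prod_i(-1)^{n_i(n_i-1)/2}\,\bar u_i^{\,n_i}.
\]
\end{defn}

A change of coordinates, of $d$ or of the normalized equation $g$ multiplies the form by the square of a unit of $M_x$. So its isometry class is well defined. Evaluating on each cyclic factor gives
\begin{equation}\label{gauss}
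\sum_{\alpha\in M}\psi(\qf{\alpha,\alpha})=\chi(\disc M)(-\tau)^\nu .
\end{equation}

\section{Milnor tubes and the ramification filtration}

We use the \'etale cohomology of diamonds, in particular base change for quasi-compact quasi-separated maps (\cite{sch}). Products of diamonds without a subscript are taken over $k$.

\subsection{Discs in the Fargues--Fontaine curve}

\begin{lmm}\label{roots}
Let $Y$ be a locally spatial diamond over $K$. Let $\pi:\widetilde Y\to Y$ adjoin compatible $p$-power roots of finitely many functions. Every sheaf of $\Lambda$-modules $\Gc$ on $Y$ is a direct summand of $R\pi_*\pi^*\Gc$, functorially in $Y$ and $\Gc$.
\end{lmm}
\begin{proof}
The $p^j$-th power map of $\A^n$ is finite flat of degree invertible in $\Lambda$. Its normalized trace splits the unit map, compatibly with $j$. Pass to the limit and pull back to $Y$.
\end{proof}

So the vanishing of cohomology, and the invertibility of a restriction map, can be checked after adjoining roots.

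\begin{context}
Let $F$ be an algebraically closed perfectoid field over $k$, with an open bounded valuation ring $F^+$. Put $A=W(F^+)\otimes_{W(k)}\Oc_K$, and let $\mathfrak n\subset A$ be the kernel of reduction modulo $F^{\circ\circ}$. Elements of $A$ are functions on $\Spd K\times\Spa(F,F^+)$, whose points are untilts over $K$ (\cite[II.1]{fs}). Elements of $\mathfrak n$ are small.

Fix $\xi\in\varpi+\mathfrak n$ whose image $\xi_0\in F^+$ is non-zero. Fix a rational number $r>1$ and put $a=\xi_0^r$. The \emph{disc of radius $r$} is the rational subset
\[
\Dc=\{|\xi|\le|\varpi|^r\}=\{|\xi|\le|[a]|\}.
\]
The two conditions agree because each forces $|\varpi|=|[\xi_0]|$. The \emph{center} of $\Dc$ is the untilt $F^\sharp$ defined by $\xi=0$. Representations of $G_K$ give sheaves on $\Dc$ by pullback from $\Spd K$.
\end{context}

\begin{prop}\label{discs}
\begin{enumerate}
\item $\RG(\Dc,\Lambda)=\Lambda$. If $p$ is odd, $\RG(\Dc,\Kc(\xi))=0$.
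\item Let $\rho$ be a smooth representation of $G_K$, possibly of infinite dimension. Restriction to the center identifies $\RG(\Dc,\rho)$ with $\rho^{\Gamma_r}$. If $\Gamma_r$ acts trivially on $\rho$, then $\rho$ is constant on $\Dc$.
\item Let $(L,\theta)$ represent $c$, with $v(c)=-r$ and $L/K$ Galois. Then $\Dc_L=\Dc\times_{\Spd K}\Spd L$ is a disjoint union of discs for the field $L$. There is one for each point above the center, and their ramification group is again $\Gamma_r$. On each of them $\theta\simeq\Ac(-c\xi)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Adjoin the $p$-power roots of $\xi/[a]$. A point of the resulting cover is an element $T$ of the tilted ring with $|T|\le1$, together with an untilt in which $\xi-[aT]$ vanishes. This element is primitive of degree one, so it determines the untilt. The cover is therefore the closed unit disc over $(F,F^+)$, and $\Kc(\xi)$ becomes $\Kc(T)$. Both assertions hold there, and Lemma \ref{roots} applies.

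(2) The disc is unchanged by an unramified extension of $K$, and its cohomology commutes with filtered colimits. So we may assume that $\rho$ factors through $H=\operatorname{Gal}(L/K)$, with $L/K$ totally ramified and non-trivial. Let $y$ be a uniformizer of $L$. Let $f$ be its minimal polynomial, multiplied by a unit $\kappa$ so that $f(0)=\varpi$.

Write the roots of $f$ in $F^\sharp$ as $y_\sigma=(y_\sigma^\flat)^\sharp$, for $\sigma\in H$. In $A[Y]$ we have
\begin{equation}\label{factor}
f(Y)=\kappa\prod_\sigma(Y-[y_\sigma^\flat])+\xi\,w(Y).
\end{equation}
Putting $Y=0$ and reducing modulo $\mathfrak n$ shows that $w(0)\in1+\mathfrak n$. Set $\xi_\sigma=y-[y_\sigma^\flat]$, and choose $b_{\sigma\sigma'}\in F$ with $b_{\sigma\sigma'}^\sharp=y_\sigma-y_{\sigma'}$. On $\Spd L\times\Spa(F,F^+)$ we then have
\begin{equation}\label{product}
-\xi\approx\kappa\prod_\sigma\xi_\sigma,\qquad \xi_{\sigma'}\equiv\xi_\sigma+[b_{\sigma\sigma'}]\pmod\xi .
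\end{equation}
At any point, if $\sigma$ minimizes $|\xi_\sigma|$, it follows that
\[
|\xi|=\prod_{\sigma'}\max(|\xi_\sigma|,|[b_{\sigma\sigma'}]|).
\]
Define $r'<r$ by $\sum_{\sigma'}\min(r',v(y_\sigma-y_{\sigma'}))=r$, and choose $b\in F$ with $v(b^\sharp)=r'$. Then $\Dc_L$ is the union of the discs $\{|\xi_\sigma|\le|[b]|\}$. Two of them coincide if $v(y_\sigma-y_{\sigma'})\ge r'$, and they are disjoint otherwise.

By Herbrand's formula (\cite[IV, \S3]{se}), the stabilizer in $H$ of one of these discs is the image $H_r$ of $\Gamma_r$. By (1), $\RG(\Dc,\rho)=\RG(H_r,\rho)$. This equals $\rho^{H_r}$ because $H_r$ is a $p$-group. If $H_r=1$, the cover is split.

(3) We may assume that $L/K$ is totally ramified. The description of $\Dc_L$ is the case $H_r=1$ of (2). We first reduce the last assertion to $L=K$.

Put $\delta=-f'(y)$. Differentiating \eqref{factor} and using \eqref{product} gives $\xi\approx\delta\xi_\sigma$ on the disc indexed by $\sigma$. We have $\Tr(1/(yf'(y)))=-1/f(0)$. So the character $\psi'(z)=\psi_L(z/\delta)$ is trivial on $\Oc_L$ and satisfies $\psi'(z/y)=\psi_k(\bar z)$. The assertion for $(K,\psi,\varpi,\xi,c)$ thus follows from the one for $(L,\psi',y,\xi_\sigma,c\delta)$.

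Assume now that $\theta$ is a character of $G_K$. After an unramified twist it cuts out a totally ramified extension, to which we apply the notation of (2). Choose $a$ and $b$ with $a^\sharp,b^\sharp\in\overline K$, and put $u=\xi_\sigma/[b]$. Since $|\xi|<|[b]|$ on $\Dc$, \eqref{product} shows that
\[
-\xi/[a]\equiv P_\sigma(u)\quad\text{modulo small functions},
\]
where $P_\sigma\in\bar k[u]$ is the reduction of $f(y_\sigma+b^\sharp u)/a^\sharp$. The polynomial $P_\sigma$ is additive. It is separable because $\Gamma_{r+}$ acts trivially on $\theta$.

So the cover of $\Dc$ is the pullback along $-\xi/[a]$ of the \'etale cover $\coprod P_\sigma$ of the affine line. The same polynomials describe, over $C$, the cover $\{f(Y)=t\}$ of the ordinary disc $\{v(t)\ge r\}$. The fibers of the two covers over the origin agree.

The ordinary cover is an $H$-torsor over $K$. Indeed, write $\sigma y=\phi_\sigma(y)$ with $\phi_\sigma\in\Oc_K[Y]$. Then $f(\phi_\sigma(Y))\approx f(Y)$ for small $Y$, so $\phi_\sigma$ acts on the reduction of the cover, and this action lifts uniquely. Let $\tilde\theta$ be the rank one sheaf attached to this torsor and to $\theta$. It remains to prove that $\tilde\theta\otimes\theta^{-1}\simeq\Ac(ct)$.

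As the $P_\sigma$ are additive, this sheaf is $\Ac(c't)$ for some $c'\in\varpi^{-r}\Oc_K$. For $t\in\varpi^r\Oc_K$, the character $\tilde\theta_t$ is trivial on the norm $\pm(\varpi-t)/\kappa$ of a root of $f-t$. Comparing with $t=0$ gives
\[
\psi_k(c't)=\theta(1-t/\varpi)^{-1}=\psi(ct/\varpi)=\psi_k(ct).
\]
Hence $c'\approx c$.
\end{proof}

\subsection{The cohomology of Milnor tubes}

\begin{context}\label{local context}
Let $x$ be a $k$-point of the special fiber of a regular flat $S$-scheme of finite type. A regular system of parameters at $x$ presents the scheme, \'etale locally, as a hypersurface $g=0$ in $\A^n_S$ with $g(0)=\varpi$. The singularity need not be isolated.

Let $B$ be the open unit polydisc over $K$. Put $T_r=\{v(g)\ge r\}\subset B$ and $T_\infty=\{g=0\}\subset B$. By \cite[Theorem 3.1]{be}, the stalk at $x$ of the nearby cycles is $\Psi=\RG(T_{\infty,C},\Lambda)$. Let $\Phi$ be the stalk of the vanishing cycles.
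\end{context}

\begin{thm}\label{tubes}
For rational $r>1$ and $v(c)=-r$, restriction to $T_\infty$ induces isomorphisms
\[
\RG(T_{r,C},\Lambda)\simeq\Psi^{\Gamma_r},\qquad \RG(T_{r,C},\Ac(-cg))\simeq\Psi_c .
\]
\end{thm}
\begin{proof}
Let $(L,\theta)$ represent $c$, with $L/K$ Galois. For the first formula take $c=0$, $L=K$ and $\theta=1$. Let $\rho$ be a smooth representation of $G_L$. We claim that restriction identifies $\RG(T_{r,L},\Ac(-cg)\otimes\rho)$ with $\RG(T_{\infty,L},\rho')$, where $\rho'$ is the summand of $\rho$ on which $\Gamma_r$ acts by $\theta^{-1}$. The theorem is the case where $\rho$ is the space of locally constant functions on $G_L$.

Treat $\rho'$ and its complement separately. By Lemma \ref{roots} we may then adjoin the $p$-power roots of the coordinates. The resulting cover of $B$ is
\[
\widetilde B=\Spd K\times\mathbb B,\qquad \mathbb B(R,R^+)=(R^{\circ\circ})^n .
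\]
For $z\in\mathbb B(R,R^+)$, the function $g$ is the value of $\xi=g([z])\in W(R^+)\otimes\Oc_K$. This element is congruent to $\varpi$ modulo $W(R^{\circ\circ})$. Its reduction modulo $\varpi$ is $\bar g(z)$, where $\bar g=g\bmod\varpi$.

Let $\mathbb B^\circ\subset\mathbb B$ be the locus where $\bar g$ is invertible. There $\xi$ defines an untilt, so the projection $\widetilde T_\infty\to\mathbb B^\circ$ is an isomorphism. Since $r>1$, we have $|\bar g(z)|=|\varpi|$ on $\widetilde T_r$. So we also have a projection $\widetilde T_r\to\mathbb B^\circ$. It is quasi-compact and quasi-separated. Its geometric fibers are discs of radius $r$, and their centers are the points of $\widetilde T_\infty$.

Push the restriction map forward to $\mathbb B^\circ$. By Proposition \ref{discs}(3), its stalks are sums of restriction maps for $\theta\otimes\rho$ from a disc to its center. Proposition \ref{discs}(2) proves the claim.
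\end{proof}

\section{The vanishing cycles of a suspension}

\subsection{The suspension of a Galois representation}

\begin{construction}
For rational $r\ge1$, let $\A^1_r$ be the reduction of the disc $\{v(t)\ge r\}$ over $C$. It is an affine line over $\bar k$ with an action of $G_K$. The sheaves $\Kc(t)$ and $\Ac(ct)$, for $v(c)=-r$, are defined on it.

Let $U$ be a tame representation. Replacing the roots of $\varpi$ by those of $\varpi-t$ extends $U$ to an equivariant tame sheaf on $\A^1_1-\{t=\varpi\}$. Let $\widetilde U$ be its extension by zero. Its stalk at $t=0$ is $U$, and the functor $U\mapsto\widetilde U$ is fully faithful. For an arbitrary representation $U$, put
\[
\Sigma U=H^1\bigl(\A^1_1,\widetilde{U^{\Gamma_{1+}}}\otimes\Kc(t)\bigr)\oplus\bigoplus_{r>1}\ \bigoplus_{v(c)=-r}U_c\otimes H^1\bigl(\A^1_r,\Ac(ct)\otimes\Kc(t)\bigr).
\]
The cohomology in the other degrees vanishes. The functor $\Sigma$ is exact. It commutes with unramified twists, and with restriction and induction for unramified extensions.
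\end{construction}

\begin{lmm}\label{eps suspension}
We have $a(\Sigma U)=a(U)$ and $\eps_0(\Sigma U)=(\chi(-1)\tau)^{a(U)}\eps_0(U)$. In the Grothendieck group,
\[
(\Sigma U)^{I'}=(U\otimes\Kc(\varpi))^{I'}\otimes(\chi(-1)q)^{\deg}.
\]
\end{lmm}
\begin{proof}
We may assume that $U$ is irreducible.

Suppose that $U$ is tame. It is induced from a character of an unramified extension. By inductivity in degree zero and the Hasse--Davenport relation, we may assume that $U=\theta$ is a character. Put $T=t/\varpi$. The norm argument in Proposition \ref{discs}(3) shows that $\tilde\theta\otimes\theta^{-1}$ has trace function $\theta^{-1}(1-T)$. Hence
\[
\Sigma\theta=\theta\otimes\Kc(\varpi)\otimes\mathfrak j^{\deg},\qquad \mathfrak j=\mathfrak g(\theta^{-1})\,\tau/\mathfrak g(\theta^{-1}\chi).
\]
When $\theta\chi$ is non-trivial on units, this is the evaluation of a Jacobi sum. Otherwise, duality with compactly supported cohomology gives $\mathfrak j=\chi(-1)q$, which is the same formula. Now use \eqref{tame eps} and $(\varpi,\varpi)=\chi(-1)$.

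Suppose that $U$ is not tame. It is induced from $U_c$, for some $c$ with $v(c)=-r$. The substitution $T=ct$ shows that $\Sigma U$ is induced from $U_c\otimes\eta$, where $\eta=\Kc(c)\otimes\tau^{\deg}$ is tame. By Brauer induction with a central character, $U$ is an integral combination of representations $\Ind_{L/K}\theta$ with $(L,\theta)$ representing $c$. Then $\Sigma U$ is the same combination of the $\Ind_{L/K}(\theta\eta)$.

Let $f_L$ be the residue degree of $L/K$. By \eqref{wild eps}, twisting by $\eta$ multiplies $\eps_0$ by
\[
\eta(c_L)^{-1}=\bigl((c_L,c_L)\,\tau^{f_Lv_L(c_L)}\bigr)^{-1}=(\chi(-1)\tau)^{r[L:K]}.
\]
Finally, $r[L:K]=a(\Ind_{L/K}\theta)$.
\end{proof}

\subsection{A Thom--Sebastiani formula}

\begin{thm}\label{suspension}
In Context \ref{local context}, let $\Phi'$ be the stalk at the origin of the vanishing cycles of the hypersurface $y^2=g$. Then $[\Phi']=-\Sigma[\Phi]$ in the Grothendieck group of representations of $G_K$.
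\end{thm}
\begin{proof}
The Milnor fiber is a double cover of $B$, and $B_C$ is acyclic. So $\Phi'=\RG(B_C,\Kc(g))$. Let $E_r$ and $E_{r+}$ be the cohomology of $\Kc(g)$ on $T_{r,C}$ and on $\{v(g)>r\}_C$.

Let $v(\lambda)=r$, and consider the scheme $\{g=\lambda T\}$ over $\Oc_C$. Let $\Fc_r$ be the restriction of its vanishing cycles to the line $\{x\}\times\A^1_r$. This is a constructible $G_K$-equivariant complex. Apply \cite[Theorem 3.1]{be} to this line and to its origin. Since $\RG(\A^1_r,\Kc(t))=0$, we obtain a triangle
\begin{equation}\label{triangle}
\RG(\A^1_r,\Fc_r\otimes\Kc(t))\longrightarrow E_r\longrightarrow E_{r+}.
\end{equation}

\emph{Step 1: for $r\ge1$, $E_{r+}$ has no $\Gamma_{r+}$-invariants.} It is enough to show that $\RG(T_{r'},\Kc(g)\otimes\rho)=0$ when $r'>r$ and $\Gamma_{r+}$ acts trivially on $\rho$. Adjoin the roots of the coordinates and project to $\mathbb B^\circ$. On each fiber, $\rho$ is constant and $\Kc(\xi)$ is acyclic, by Proposition \ref{discs}.

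\emph{Step 2: for $r>1$, $\Gamma_r$ acts trivially on the fiber of $\Phi'\to E_r$.} This fiber is $\RG(B_C,\Gc)$, where $\Gc$ is the extension by zero of $\Kc(g)$ from the complement of the closure of $T_r$. We must show that $\RG(\widetilde B,\Gc\otimes\rho)=0$ if $\rho^{\Gamma_r}=0$.

Let $R\subset\Spd K\times\Spd K\times\mathbb B$ be the locus where each of the two untilts lies in the disc of radius $r$ centered at the other. Equivalently, their integral rings are the same quotient of the Witt vectors modulo $\varpi^r$. Both projections $p_1,p_2:R\to\widetilde B$ have discs of radius $r$ as fibers. The two values of $g$ agree modulo $\varpi^r$, so $p_1^*\Gc\simeq p_2^*\Gc$. Therefore
\[
\RG(\widetilde B,\Gc\otimes\rho)=\RG(R,p_1^*\Gc\otimes p_1^*\rho)=\RG(R,p_2^*\Gc\otimes p_1^*\rho).
\]
The last term vanishes, by Proposition \ref{discs}(2) applied to the fibers of $p_2$.

\emph{Step 3: the wild part.} Let $r>1$. By Theorem \ref{tubes}, $\RG(\A^1_r,\Fc_r\otimes\Ac(-ct))$ is $\Phi_c$ if $v(c)=-r$, and $\Phi^{\Gamma_r}$ if $c=0$. Adjunction gives an equivariant map
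\[
\Phi^{\Gamma_r}\oplus\bigoplus_{v(c)=-r}\Phi_c\otimes\Ac(ct)\longrightarrow\Fc_r .
\]
Its cone is acyclic after every linear Artin--Schreier twist, so the cone vanishes by Fourier inversion. Now take the parts of \eqref{triangle} that are fixed by $\Gamma_{r+}$ and have no $\Gamma_r$-invariants. By Steps 1 and 2, this part of $[\Phi']$ is the corresponding part of $-\Sigma[\Phi]$.

\emph{Step 4: the tame part.} Choose compatible $p$-power roots of $\varpi$. They generate a field $K_\infty$ and define $\varpi^\flat\in C^\flat$. The cover $\widetilde B_C$ has the \'etale site of the open polydisc over $C^\flat$. Put $g^\flat=\bar g+\varpi^\flat$. Expanding $g([z])$ in Teichm\"uller representatives gives
\[
|g-(g^\flat)^\sharp|<\max(|\varpi|,|g^\flat|).
\]
So the two functions define the same tube of radius $1$, the same map from it to $\A^1_1$, and the same Kummer sheaf outside it. By Lemma \ref{roots}, $\Fc_1$ and the fiber of $\Phi'\to E_1$ are $G_{K_\infty}$-equivariant direct summands of their analogues for $g^\flat$.

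These analogues are computed from the function $s=-\bar g=\varpi^\flat-g^\flat$, which is defined over $k$. Nearby cycles over a trait commute with arbitrary base change (\cite[Th\'eor\`eme 2.1]{or}). So they come from complexes of representations of $G_{k((s))}$, pulled back to discs around $s=0$ and extended by zero at $s=0$.

A finite extension of $\bar k((s))$ pulls such a disc back to a disc, and wild inertia acts trivially on the reduction of the latter. This has two consequences.
\begin{itemize}
\item Each such extension by zero is acyclic on every disc around $s=0$. Hence the analogue of the fiber vanishes, and $\Phi'\simeq E_1$.
\item The cohomology sheaves of the analogue of $\Fc_1$ have the form $\widetilde U$, with $U$ tame.
\end{itemize}
The group $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. So the cohomology sheaves of $\Fc_1^{\Gamma_{1+}}$ also have the form $\widetilde U$. Their stalks at $t=0$ are the cohomology groups of $\Phi^{\Gamma_{1+}}$, by Theorem \ref{tubes} as $r\to1$. Take $\Gamma_{1+}$-invariants in \eqref{triangle} for $r=1$, and use Step 1.
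\end{proof}

\section{Root numbers of double covers of surfaces}

\subsection{Euler numbers}

Let $Y$ be a smooth projective surface over a field of characteristic different from $2$. Let $\Nc$ be a line bundle, and let $\omega$ be a section of $\Omega^1_Y\otimes\Nc^2$ with non-degenerate zeros. At a zero $z$, put $\operatorname{ind}_z=\det(\partial\omega_i/\partial z_j)$, which is well defined up to squares. Define the Witt class
\[
Q(Y)=\qf{-2}\sum_{\omega(z)=0}\Tr\qf{\operatorname{ind}_z}.
\]
By \cite[Theorem 1.1]{bw}, the sum is the class of the self-dual complex of global sections of the Koszul complex. Up to a universal sign, this is the class of its middle term $\RG(Y,\Omega^1_Y)$. So $Q(Y)$ is independent of $\omega$ and $\Nc$, and it is defined over the base of any smooth projective family.

Consider a node $\sum_{i=1}^3u_iz_i^2=0$, and a form $\omega$ with value $dz_1$ at the origin. Put $b=-au_1u_2u_3$. We record two computations.
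\begin{enumerate}
\item[(a)] On the smoothing $\sum u_iz_i^2=a$, the zeros near the origin are defined over the extension by $\sqrt{a/u_1}$ and have index $u_2u_3$. They contribute $\qf{-u_2u_3}+\qf b$ to $Q$. By the Picard--Lefschetz theory (\cite[XV]{sga7}), the vanishing cycle spans an orthogonal summand $\Kc(b)$ of $H^2(\Lambda(1))$.
\item[(b)] On the minimal resolution, the zeros on the exceptional curve are defined over the extension by $\sqrt{-u_2u_3}$ and have index $-1$. They contribute $\qf{-u_2u_3}+\qf1$. The exceptional curve spans a trivial summand of $H^2(\Lambda(1))$.
\end{enumerate}

\subsection{Comparison with \'etale cohomology}

Let $P$ be a product of projective spaces over $S$. Let $P'_K\subset P_K$ be a smooth complete intersection surface, cut out by sections of a sufficiently ample line bundle. Let $s$ be a section of the square of a sufficiently ample line bundle on $P$, cutting out a nodal curve on $P'_K$. Let $Y$ be the minimal resolution of the double cover $y^2=s$ of $P'_K$.

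\begin{prop}\label{surfaces}
We have $W(H^2(Y_{\overline K},\Lambda(1)))=\gamma(Q(Y))$. The other cohomology groups of $Y_{\overline K}$ are unramified.
\end{prop}
\begin{proof}
The second assertion holds because $H^1=H^3=0$, by the weak Lefschetz theorem.

Scale the equations so that they are integral. Let $\mathfrak B$ be the henselization, at their reduction, of the affine space over $S$ of all such equations. Over the open subset where the double cover is smooth, we have an orthogonal local system $H=R^2\Lambda(1)$ and the class $Q$. Represent $Q$ by a form over the function field. We claim that
\begin{equation}\label{generic}
sw(H)=hw(Q)(1+\eta)\qquad\text{for some }\eta\in H^1(k,\Z/2).
\end{equation}

By Bertini's theorem, the family is smooth over the generic point of the special fiber of $\mathfrak B$. The other points of codimension one have characteristic zero, and the fibers over them have at worst nodes. These come from one node of the branch curve, or from one node of $P'$ off the branch curve.

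Over the henselization at such a point, (a) gives
\[
H=H_0\oplus(\Kc(a)\otimes H_1),\qquad Q=Q_0+\qf aQ_1 .
\]
Here $H_0,H_1,Q_0,Q_1$ are unramified. Moreover $H_1=\Ind\Kc(b/a)$ and $Q_1=\Tr\qf{b/a}$, for the \'etale algebra of the nodes. So $H_1$ and $Q_1$ have the same rank and the same determinant.

It follows that $sw_1(H)-hw_1(Q)$ is unramified in codimension one. By purity it is a class $\eta\in H^1(k,\Z/2)$. Replace $Q$ by its sum with a rank one form of discriminant $\eta$. Then $H_0$ and $Q_0$ also have the same determinant at each point of codimension one. By the Whitney formula, $sw_2(H)-hw_2(Q)$ now has no residues. By Gabber's purity theorem (\cite{fu}), it comes from $\operatorname{Br}(\mathfrak B)[2]=\operatorname{Br}(k)[2]=0$. This proves \eqref{generic}.

Choose $s'$ so that $s+ts'$ smooths the nodes with thickness $t$. Specialize \eqref{generic} to this $K((t))$-point. This is possible because the cohomology of a regular local ring in degrees at most $2$ injects into that of its fraction field. Let $L$ be the \'etale $K$-algebra of the nodes. By (a) and (b), there is $b_0\in L^\times$ such that over $K((t))$
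\[
H=H^2(Y_{\overline K},\Lambda(1))+\Ind_L(\Kc(tb_0)-1),\qquad Q=Q(Y)+\Tr_L(\qf{tb_0}-\qf1).
\]
Apply the specialization map $H^*(K((t)),\Z/2)\to H^*(K,\Z/2)$ that kills $(t)$. The proposition follows from \eqref{sw hw} and \eqref{ind}.
\end{proof}

\section{The comparison theorem}

\begin{context}
From now on $X$ is an arithmetic surface as in the introduction. We allow ourselves to replace $K$ by an unramified extension of large odd degree. This is justified in the proof of Theorem \ref{main}. A general section can then be chosen in any non-empty Zariski open set.
\end{context}

\subsection{Seven surfaces}

The sheaf $\Tc^1=\mathcal Ext^1(\Omega^1_{X/S},\Oc_X)$ is invertible on $Z$. A local equation $g$ of $X$ gives it a generator $g^\vee$. The following lemma uses the triviality of $\Tc^1$ on $Z_{\mathrm{red}}$, which goes back to \cite{bl} and \cite{ks}.

\begin{lmm}\label{root of T}
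There are a line bundle $\Tc$ on $X$ and an isomorphism $\Tc^2|_Z\simeq\Tc^1$ with the following property. At each closed point $x\in Z$, and for each equation with $g(0)=\varpi$, the value of $g^\vee$ is a square in $\Tc^2\otimes k(x)$.
\end{lmm}
\begin{proof}
Let $g$ be an equation of $X$ in an \'etale chart of $\A^2_S$. Let $\varphi$ be the lift of the $q$-Frobenius given by $x_i\mapsto x_i^q$. At a closed point $x\in Z$ with lift $\tilde x$, the function $(\varphi(g)-g^q)/\varpi$ has value $(g(\tilde x)/\varpi)^q$. So its product with $(g^\vee)^q$ has, at every closed point, the value of the $q$-th power of the normalized generator. These products therefore glue to a trivialization of $(\Tc^1)^q$ on $Z_{\mathrm{red}}$.

A $p$-power of it lifts to a trivialization of $(\Tc^1)^N$ on $Z$, where $N$ is odd. Take $\Tc|_Z=(\Tc^1)^{(1-N)/2}$. This extends to $X$, because $X_k$ has dimension one and $\Oc_K$ is complete.
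\end{proof}

The sheaf of derivations of $X/S$ is invertible. Near a point of $Z$ it is generated by
\[
\partial=g_2'\,\partial/\partial x_1-g_1'\,\partial/\partial x_2 .
\]
This vector field preserves $J$, and it is non-zero as a tangent vector outside $Z_0$. We call a section $h$ of a line bundle on $X$ \emph{transversal} if it has finitely many zeros on $X_k$ and $\partial h\ne0$ at each of them. Its divisor is then regular and horizontal, and it avoids $Z_0$.

\begin{construction}
Embed $X$ with codimension $e\ge2$ in a product of projective spaces $P$ over $S$, in such a way that $\omega_{X/S}$ and $\Tc$ extend to $P$. Let $\Ic$ be the ideal of $X$, and let $\Lc$ be a sufficiently ample line bundle. Choose general sections $f_1,\dots,f_e$ of $\Ic\otimes\Lc^2$, and put $P'=V(f_1,\dots,f_{e-1})$.

General $e-1$ sections of a globally generated bundle of rank $e$ are independent everywhere on the curve $X_k$. So $X$ is a Cartier divisor in $P'$. By Bertini's theorem, $P'$ is regular, and it is smooth over $S$ outside $Z$. The normal bundle $\Nc$ of $X$ in $P'$ extends to $P$ by adjunction. We obtain the following sections.
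\begin{itemize}
\item The divisor of $f_e$ on $P'$ is $X+X''$. So $f_e$ induces $\sigma\in H^0(X,\Nc^{-1}\otimes\Lc^2)$, which cuts out $X\cap X''$.
\item The first order neighborhood of $X$ in $P'$ gives $\kappa\in H^0(Z,\Tc^1\otimes\Nc^{-1})$. If $P'$ is locally $g=t\theta$, with $t$ an equation of $X$, then $\kappa$ is given by $\theta$. Its zeros are the points where $P'$ is not smooth over $S$.
\end{itemize}
Let $\tilde\kappa\in H^0(X,\Tc^2\otimes\Nc^{-1})$ be a general lift of $\kappa$. Put
\[
h=\tilde\kappa\sigma\in H^0(X,\Mc^2),\qquad \Mc=\Tc\otimes\Nc^{-1}\otimes\Lc,
\]
and let $G\in H^0(P,\Mc^2)$ be a general lift of $h$. These lifts exist by Serre vanishing, since $\Nc^{-1}$ grows with $\Lc$. We make this construction three times and index the results by $j=1,2,3$.
\end{construction}

\begin{lmm}
For general choices, the six sections $\tilde\kappa_j,\sigma_j$ are transversal and have pairwise disjoint zero sets. For each $i$, the divisor $X+X_i''+\sum_{j>i}\operatorname{div}G_j$ on $P_i'$ has no triple points and has relative normal crossings outside $Z$. Its summands other than $X$ are smooth over $S$.
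\end{lmm}
\begin{proof}
For large $\Lc$, our linear systems generate first order jets of $\Ic/\Ic^2$ along $X_k$, and first order jets on $P_k-X_k$. The section $\sigma$ is the image of $f_e$ in the line bundle $(\Ic/\Ic^2)/(f_1,\dots,f_{e-1})$, suitably twisted. Likewise, $\kappa$ is the image of $f_{e-1}$ in the quotient of $\Ic/\Ic^2|_Z$ by $f_1,\dots,f_{e-2}$ and by the line $(\Tc^1)^\vee$.

At a point outside $Z_0$, the vanishing of the value and of the derivative along $\partial$ are two independent linear conditions. As $X_k$ is a curve, general sections are transversal and avoid any given finite set. The same argument applies to $\tilde\kappa$ outside $Z$.

Suppose that another summand of the divisor passes through $x\in X_k$. Then $P_i'$ is smooth at $x$, because $x$ is not a zero of $\kappa_i$. The equation of that summand has non-zero derivative along $\partial$, so the summand is smooth at $x$. Outside $X$, the assertions are Bertini's theorem.
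\end{proof}

\begin{construction}
For $I\subset\{1,2,3\}$, put $h_I=\prod_{j\in I}h_j$, and let $\Delta_I\subset Z$ be the finite set of zeros of $h_I$ on $Z$. The sets $\Delta_1,\Delta_2,\Delta_3$ are disjoint. For $I\ne\emptyset$ and $i=\min I$, consider the section
\[
s_I=f_{e,i}\prod_{j\in I,\ j\ne i}G_j
\]
on $P_i'$. Let $P_I$ be the blow-up of $P_i'$ along the double locus of $\operatorname{div}s_I$. The exceptional divisor has multiplicity $2$ in the total transform. So there is a double cover $Y_I\to P_I$, branched along the strict transform of $\operatorname{div}s_I$, that is birational to $y^2=s_I$. We identify $X$ with its strict transform. The generic fiber of $Y_I$ is a surface to which Proposition \ref{surfaces} applies.
\end{construction}

\subsection{The local structure}

\begin{prop}\label{local structure}
The scheme $Y_I$ is smooth over $S$ outside $Z$. Formally at a closed point $x\in Z$, the cover $Y_I\to P_I$ is
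\[
\{g=y^2h_I\}\longrightarrow\{g=th_I\},\qquad t=y^2 .
\]
Here $g(0)=\varpi$, and $h_I$ is expressed in a trivialization that is a square and is lifted to $\Oc_{K_x}[[x_1,x_2]]$.
\end{prop}
\begin{proof}
Near $x$, write $P_i'$ as $g=t_0\theta_0$, and write $s_I=t_0\rho$. If $\rho(x)=0$, then $P_i'$ is smooth at $x$ with $dt_0(x)=0$ and $d\rho(x)\ne0$. The chart $\rho=t_0t'$ of the blow-up is then smooth over $S$, and so is the branch divisor $t'=0$ in it. This proves the first assertion.

In all cases, put $t_0=\rho t$. Then $P_I$ is $g=t\theta(x_1,x_2,t)$ near $x$, and $Y_I$ is $t=y^2$. By Lemma \ref{root of T}, $\theta|_{t=0}$ is congruent modulo $J$ to $h_I$ times the square of a unit. Rescaling $y$, we may assume that this unit is $1$. If $h_I$ is a unit, then $\theta/h_I$ is a square and we are done.

Otherwise $h=h_I$ vanishes at $x$ and $\partial h$ is a unit. Choose a vector field $\partial_0$ and functions $\alpha_0,\alpha_1$ on the plane with
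\[
\theta|_{t=0}-h=\partial_0g+\alpha_0g,\qquad \partial g+\alpha_1g=0 .
\]
For $\lambda\in\Oc_{K_x}[[x_1,x_2,t]]$, put $\mathbf v=\partial_0+\lambda\partial$ and $\alpha=\alpha_0+\lambda\alpha_1$. Taylor's formula gives
\[
(1+t\alpha)\cdot(g-t\theta)\bigl((x_1,x_2)+t\mathbf v,\,t\bigr)-(g-th)=t^2F(\lambda),
\]
where $F$ is a restricted power series in $\lambda$. Modulo the maximal ideal,
\[
F(\lambda)\equiv\text{constant}+\tfrac12\operatorname{Hess}g(\mathbf v,\mathbf v)-\mathbf v(\theta).
\]
Differentiating $\partial g+\alpha_1g=0$ shows that $\partial$ lies in the kernel of the Hessian at $x$. So the Hessian term does not depend on $\lambda$, and $\partial\theta(x)=\partial h(x)\ne0$. Thus $F$ reduces to a polynomial of degree one, and it has a root by Hensel's lemma. The corresponding change of coordinates fixes $t$ and takes the ideal $(g-t\theta)$ to $(g-th)$.
\end{proof}

For $x\in Z_0$, let $\nu_x$ be the length of $M_x$ over $\Oc_{K_x}$. Let $\chi_x$ be the Legendre symbol of $k(x)$, and put $\gamma_x=|M_x|^{-1/2}\sum_{\alpha\in M_x}\psi(\qf{\alpha,\alpha})$.

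\begin{prop}\label{coherent side}
There are constants $\gamma'_x$, for $x\in\Delta_{\{1,2,3\}}$, such that for every $I\ne\emptyset$
\[
\gamma(Q(Y_{I,K}))=\prod_{x\in Z_0}\chi_x(h_I(x))^{\nu_x}\gamma_x\cdot\prod_{x\in\Delta_I}\gamma'_x .
\]
\end{prop}
\begin{proof}
Choose a general section $\omega$ of $\Omega^1_{P_I/S}$ twisted by the square of a sufficiently ample line bundle. We may assume the following.
\begin{itemize}
\item On the special fiber, $\omega$ has finitely many zeros on the smooth locus of $P_I$ and on that of the branch divisor. It does not vanish at any point of $Z$.
\item The function $\omega(\partial)$ has finitely many zeros on $X_k$, none of them in $\Delta_I$.
\item The pullback of $\omega$ to $Y_{I,K}$ has non-degenerate zeros.
\end{itemize}
Group the zeros on $Y_{I,K}$ according to their specializations $x$. If $x\notin Z$, they form the generic fiber of a finite complete intersection in a smooth scheme, and they contribute $1$ by \eqref{lattice}. For $x\in Z$ we compute over $K_x$, using Proposition \ref{local structure}.

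\emph{Case $x\notin\Delta_I$.} Then $x_1,x_2$ are coordinates on $P_I$, and we may assume that $\omega=\omega_1dx_1+\omega_2dx_2$ with $\omega_1$ a unit. The zeros specializing to $x$ lie on the branch curve $X_K$. They are the points of $R_K$, where
\[
R=\Oc_{K_x}[[x_1,x_2]]/(\phi,g),\qquad \phi=\omega(\partial)=\omega_1g_2'-\omega_2g_1' .
\]
We have $\omega|_X=(d\cdot\phi/g_2)\,dx_1$. So the derivative of $\omega|_X$ at such a point has the square class of $d\cdot\Jac(\phi,g)$.

At that point $\omega=(\omega_1/g_1)\,dg$, and $g=h_Iy^2$ on $Y_I$. The index on $Y_I$ is therefore
\[
\frac{2h_I\omega_1}{g_1}\cdot d\cdot\Jac(\phi,g)=\frac{2h_I\omega_1}{g_1'}\Jac(\phi,g).
\]
Hence the contribution to $Q$ is $\Tr\qf{-u\Jac(\phi,g)}$, with $u=g_1'/(h_I\omega_1)$. We have $R/u=M_x$, and the transformation law for residues gives
\[
\Res\Bigl[\frac{\alpha^2dx_1dx_2}{\phi,g,u}\Bigr]=\Res\Bigl[\frac{h_I\alpha^2dx_1dx_2}{g_2',g,g_1'}\Bigr]=\Res\Bigl[\frac{h_I\alpha^2dx_1dx_2}{g_1',g_2',g}\Bigr].
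\]
By \eqref{lattice}, the contribution is $\chi_x(h_I(x))^{\nu_x}\gamma_x$. It is $1$ if $x\notin Z_0$.

\emph{Case $x\in\Delta_j$, with $j\in I$.} No zero specializing to $x$ lies on the branch curve, because $\omega(\partial)$ is a unit. Put $E=g-th_I$, and lift $\omega$ to the ambient space with coordinates $(x_1,x_2,t)$. The zeros on $P_{I,K}$ specializing to $x$ are the points of $R_K$, where
\[
R=\Oc_{K_x}[[x_1,x_2,t,\epsilon]]/(\nabla E-\epsilon\omega,\,E).
\]
This ring is finite over $\Oc_{K_x}$, since $x$ is an isolated non-smooth point of $P_I$. Let $\Jac$ be the Jacobian determinant of its four equations. Expanding it along the last row and column shows that the index of $\omega$ on $P_{I,K}$ is $\epsilon\Jac$, up to squares. Above each zero, $Y_I$ is the extension by $\sqrt t$. So the contribution to $Q$ is
\[
\Tr\qf{-\epsilon\Jac}+\Tr\qf{-t\epsilon\Jac}.
\]
In $R$ we have $\epsilon\,\omega(\partial)=\partial E=-t(\partial h_I+\alpha_1h_I)$, with $\alpha_1$ as in the previous proof. So $t/\epsilon$ is a unit, and the second summand has Weil index $1$.

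By \eqref{lattice}, the first summand gives the normalized Gauss sum of the residue form with denominators $(\nabla E,E)$. This depends only on the formal germ $\{E=0\}$, because multiplying $E$ by a unit changes the form by a fourth power. After rescaling $t$, the germ is $\{g=th_j\}$. It does not depend on $I$, so we can take this Gauss sum as $\gamma'_x$.
\end{proof}

\subsection{Cancellation of the twists}

We now write $V=-[\RG(X_{\bar k},R\Phi\Lambda)]$ for the reduction modulo $\ell$ of the class in the introduction. Put $R_I=[\RG(Z_{\bar k},R\Phi_{Y_I}\Lambda)]$ for $I\ne\emptyset$, and $R_\emptyset=\Sigma V$.

\begin{prop}\label{galois side}
The virtual representation $R=\sum_I(-1)^{|I|}R_I$ satisfies $\eps'(R)=1$ and $a'(R)=0$.
\end{prop}
\begin{proof}
Consider constructible sheaves on $Z_{\bar k}$ with a compatible continuous action of $G_K$. Every irreducible representation of inertia extends to its stabilizer in $G_K$, since the quotient is procyclic. So, by Clifford theory, the Grothendieck group of these sheaves is generated by the classes $\Ind_{K'/K}(\Mc\boxtimes\rho)$. Here $K'/K$ is unramified, $\Mc$ is a constructible sheaf on $Z$ over the residue field of $K'$, and $\rho$ is a representation of $G_{K'}$.

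Write $-[R\Phi_X\Lambda]$ in this way, and replace each $\rho$ by $\Sigma\rho$. We get a class $\Gc$ with $[\RG(Z_{\bar k},\Gc)]=R_\emptyset$. Its stalk at each closed point $x$ is $-\Sigma[(R\Phi_X\Lambda)_x]$.

By \cite{be}, the stalks of vanishing cycles depend only on completed local rings. So Proposition \ref{local structure} and Theorem \ref{suspension} show that $R\Phi_{Y_I}\Lambda$ and $\Gc\otimes\Kc(h_I)$ have the same stalks at all closed points of $Z-\Delta_I$. By Chebotarev's theorem they have the same class there.

We split $R$ according to the decomposition of $Z$ into $\Delta=\Delta_{\{1,2,3\}}$ and $Z-\Delta$. We use the following observation.
\begin{quote}
$(*)$ If $\eta_1,\eta_2$ are unramified characters of a local field, then every class of the form $U\otimes(1-\eta_1)(1-\eta_2)$ has trivial conductor and trivial local constant.
\end{quote}

Let $x\in\Delta_j$. For $j\notin I$, the stalk at $x$ is $\Gc_x\otimes\Kc(h_I(x))$. For $j\in I$, the germ of $Y_I$ is the unramified quadratic twist of $\{g=y^2h_j\}$ by $h_{I-\{j\}}(x)$. So the stalk is
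\[
B_x^++B_x^-\otimes\Kc(h_{I-\{j\}}(x)),
\]
where $B_x^\pm$ are the eigenspaces of $y\mapsto-y$ on the vanishing cycles of that germ. In the alternating sum over $I$, the terms $B_x^+$ cancel. The other terms form two classes of the kind in $(*)$. So $x$ contributes trivially.

On $Z-\Delta$, the contribution is a combination of classes $\Ind_{K'/K}(N\otimes\Sigma\rho)$, where
\[
N=\Bigl[\RG_c\Bigl((Z-\Delta)_{\bar k},\ \Mc\otimes\prod_{j=1}^3(1-\Kc(h_j))\Bigr)\Bigr].
\]
The class $N$ is unramified, so it is enough to prove that it has rank $0$ and determinant $1$. By $(*)$ we may remove finitely many points, and so assume that $\Mc$ is lisse on a smooth affine curve. At each point of the smooth compactification, at least two of the sheaves $\Kc(h_j)$ are unramified, because the $\Delta_j$ are disjoint.

The virtual coefficient sheaf has generic rank $0$. By $(*)$, all its local conductors and local constants are trivial. The Grothendieck--Ogg--Shafarevich formula gives rank $0$. Deligne's product formula for sheaves with finite monodromy (\cite[7.11]{de1}) expresses the determinant of Frobenius as the product of the local constants, so it equals $1$.
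\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $p$ be odd. Let $X$ be a regular projective flat $S$-scheme whose generic fiber is a geometrically connected curve. Then, for every prime $\ell\ne p$,
\[
\eps_0\bigl(-[\RG(X_{\bar k},R\Phi\overline\Q_\ell)],\psi\bigr)=\tau^\mu\,q^{(\mu-\nu)/2}\sum_{\alpha\in M}\psi(\qf{\alpha,\alpha}).
\]
If $X_k$ has $m$ irreducible components, the root number of the Jacobian of $X_K$ is
\[
w=(-1)^{m-1+\nu}\,\chi\bigl((-1)^{(\mu+\nu)/2}\disc M\bigr).
\]
\end{thm}
\begin{proof}
We start with $\overline\Q_\ell$-coefficients. The vanishing cycles triangle gives
\[
[H^1(X_{\overline K})]=V+[H^1(X_{\bar k})]-[H^2(X_{\bar k})]+[H^2(X_{\overline K})].
\]
Since $X$ is regular, $H^1(X_{\bar k})$ is the space of inertia invariants of $H^1(X_{\overline K})$ (\cite[IX]{sga7}, \cite{bl}). The space $H^2(X_{\bar k})(1)$ is the permutation representation on the geometric components. On it, $\det(-\Fr)=(-1)^m$.

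The $\eps$-factor of the Jacobian is $wq^{\mathfrak f}$, where $\mathfrak f$ is its conductor exponent. It is the quotient of $\eps_0(H^1(X_{\overline K}))$ by $\det(-\Fr)$ on the inertia invariants. Hence
\begin{equation}\label{sign}
\eps_0(V)=(-1)^{m-1}w\,q^\mu .
\end{equation}
This is independent of $\ell$. By \eqref{gauss}, the two assertions of the theorem are equivalent.

Both sides of the first formula are $\pm q^\mu$, so it is enough to compare them modulo one odd prime $\ell$. An unramified extension of odd degree raises both sides to that odd power, by the Hasse--Davenport relation. So such extensions are harmless. We now return to coefficients in $\Lambda$.

For $I\ne\emptyset$, the class $R_I$ differs from $H^2(Y_{I,\overline K},\Lambda)$ by an unramified class. Proposition \ref{surfaces} and \eqref{deligne} give
\begin{equation}\label{each I}
\eps'(R_I)=\gamma_I\,q^{3a'(R_I)/2},\qquad \gamma_I=\gamma(Q(Y_{I,K})).
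\end{equation}
Put $\gamma_\emptyset=\prod_{x\in Z_0}\gamma_x$. By Proposition \ref{coherent side}, the alternating product of the eight numbers $\gamma_I$ is $1$. By Proposition \ref{galois side}, it follows that \eqref{each I} also holds for $I=\emptyset$.

It remains to pass from $\eps'$ to $\eps_0$. The class $(V\otimes\Kc(\varpi))^{I'}$ is that of the space $(H^1(X_{\overline K},\Lambda)\otimes\Kc(\varpi))^{I'}$. This space is symplectic, of dimension $2n$ say, and $\Fr$ acts on it with multiplier $q$. By Lemma \ref{eps suspension}, $(\Sigma V)^{I'}$ has dimension $2n$, and $\det(-\Fr)=q^{3n}$ on it. Therefore $\eps_0(\Sigma V)=\gamma_\emptyset\,q^{3\mu/2}$. Using Lemma \ref{eps suspension} again,
\[
\eps_0(V)=\frac{\gamma_\emptyset\,q^{3\mu/2}}{(\chi(-1)\tau)^\mu}=\tau^\mu q^{\mu/2}\gamma_\emptyset .
\]
This is the first formula, because $\gamma_\emptyset=q^{-\nu/2}\sum_{\alpha\in M}\psi(\qf{\alpha,\alpha})$.
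\end{proof}

\section{Some examples, and remarks on the hypotheses}

Suppose that two components of multiplicities $i,j$ prime to $p$ cross normally at a rational point. This point contributes $1$ to $\nu$ and $-ij$ to $\disc M$. For elliptic curves with $p\ge5$ and rational components, the theorem gives the following values, which agree with \cite{ro}.
\[
\begin{array}{c|ccccc}
\text{type}&m&\mu&\nu&\disc M&w\\ \hline
\mathrm{I}_0^*&5&6&4&1&\chi(-1)\\
\mathrm{IV}^*&7&8&6&3&\chi(-3)\\
\mathrm{III}^*&8&9&7&-2&\chi(-2)\\
\mathrm{II}^*&9&10&8&1&\chi(-1)
\end{array}
\]
For a wild example, take $y^2=x^p+a$ over $\Z_p$ with $v(a)=1$. Then $m=1$ and $\mu=\nu=2p-1$, and the theorem gives $w=-\chi(-2a/p)$. This agrees with \cite{bi2}.

Theorems \ref{tubes} and \ref{suspension} hold in every dimension. The assumption that $X_K$ is a curve enters in \S6. It ensures that $P'$ is regular and that the sets $\Delta_j$ are finite and disjoint. In higher dimension the $\Delta_j$ would be divisors in $Z$ that meet each other, and our cancellation argument does not apply to them.

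Theorem \ref{tubes} also holds for $p=2$. In that case, however, the quadratic Kummer sheaf is wildly ramified, and we have no analogue of Lemma \ref{eps suspension}. Takeuchi's result in characteristic $2$ (\cite{ta}) suggests that the discriminant should then be replaced by an Arf invariant.

\end{document}
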